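\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{question}{Question}
\newtheorem*{questions}{Questions}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title{Embeddings into finitely presented simple amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely presented residually finite amenable group embeds in a finitely presented simple amenable group. The same conclusion follows for all finitely generated amenable linear groups and all finitely generated metabelian groups. Applied to the residually finite Kharlampovich groups, the theorem shows that no recursive function bounds the complexity of the Word Problem in finitely presented simple amenable groups.
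\end{abstract}

\maketitle

\section*{Introduction}

Starting from a question of Vershik about the Kharlampovich groups, Cavaleri \cite{C1} studied when the F\o lner sets of an amenable group can be produced by an algorithm. For a recursively presented amenable group, one can compute F\o lner sets as lists of words without repetitions if and only if the Word Problem is solvable \cite{C2}. Solvability of the Word Problem has in turn an algebraic meaning. By the Boone--Higman conjecture \cite{BH}, recently proved in \cite{O1}, it is equivalent to embeddability in a finitely presented simple group. It is natural to look for the same characterization inside the class of amenable groups.

\begin{question}
Does every finitely generated amenable group with solvable Word Problem embed in a finitely presented simple \emph{amenable} group?
\end{question}

The first infinite finitely generated simple amenable groups are due to Juschenko and Monod \cite{JM}. Kionke and Schesler \cite{KS} embedded every finitely generated residually finite amenable group in a finitely generated simple amenable group. None of these infinite simple groups is finitely presented. The first finitely presented examples were found in 2026 \cite{O2}; they are specific groups of polygon exchanges.

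We answer the question for the groups whose Word Problem is solved by McKinsey's algorithm.

\begin{thmA}
Every finitely presented residually finite amenable group embeds in a finitely presented simple amenable group.
\end{thmA}

It follows that the answer is positive for all amenable linear groups, in particular polycyclic groups, and for all metabelian groups. It also follows that finitely presented simple amenable groups can have arbitrarily hard Word Problem. We do not settle the question in general: our construction needs the given group to act faithfully on a sequence of finite sets.

The simple group is an alternating full group in the sense of Nekrashevych \cite{Ne}. From \cite{O2} we take the division of the proof into three parts: a finitely presented central cover, finite generation of the Schur multiplier, and amenability by means of a correlated random field. The proofs in \cite{O2} rest on the arithmetic of polygons, and each part needs a different argument here. Our dynamical system is built with the fixed-point method of Durand, Romashchenko and Shen \cite{DRS}. The given group appears as a group of germs at a singular point, an idea familiar from \cite{JNS}.

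\subsubsection*{Section \ref{C}} We show that an alternating full group has a finitely presented central cover if finitely many local relations determine the action. The commutation of clopen sets must be among their consequences.

\subsubsection*{Section \ref{X}} We construct a hierarchical tiling of the plane. At very sparse scales it contains drawings of finite covers of a presentation complex of the given group. Each drawn edge is folded onto itself like a zipper, so that local relations define the long jump between its ends.

\subsubsection*{Section \ref{R}} We prove that this system satisfies the hypothesis of Section \ref{C}.

\subsubsection*{Section \ref{H}} We bound its homology in low degrees and deduce finite presentability, using a theorem of Li \cite{Li}.

\subsubsection*{Section \ref{A}} We prove amenability with a Gaussian field spread over the scales between two consecutive drawings.

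\subsubsection*{Section \ref{E}} We deduce Theorem A and its corollaries.

\begin{questions}${}$

\noindent 1. Does Theorem A hold for finitely generated residually finite amenable groups with solvable Word Problem?

\noindent 2. Is there a recursive bound for the F\o lner functions of finitely presented simple amenable groups?
\end{questions}

\section*{Preliminaries}

Let $P$ be a free product of finitely many groups of order two, acting minimally on a Cantor set $X$, and let $\G$ be the groupoid of germs. Fix $n\ge100$. The copies of $X$ in $X_n=X\times\{1,\dots,n\}$ are called \emph{sheets}. Let $\mathsf F$ be the group of homeomorphisms of $X_n$ that are locally of the form $(x,i)\mapsto(wx,j)$, with $w\in P$.

A \emph{leg} over a clopen set $U\subset X$ is a map $U\to X_n$, $x\mapsto(wx,i)$. Let $\Gamma\triangleleft\mathsf F$ be generated by the $3$-cycles that permute three legs over the same set with disjoint images. The group $\Gamma$ is simple \cite[Theorem 4.1]{Ne}.

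We say that \emph{comparison} holds if there is an invariant probability measure $\mu$ on $X_n$ such that, for clopen sets with $\mu(U)<\mu(V)$, some injection $U\to V$ is locally of the above form.

\begin{lemma}\label{mult}
Suppose that comparison holds, that $H_2(\G;\Z)$ is finitely generated, and that $H_0(\G;\F_2)$ and $H_1(\G;\F_2)$ are finite. Then $H_2(\Gamma;\Z)$ is finitely generated.
\end{lemma}

\begin{proof}
We first check, as in \cite{O2}, that $\Gamma=[\mathsf F,\mathsf F]$. Let $O\ne\emptyset$ be clopen, and cut its complement into clopen sets $V_j$ of measure less than $\mu(O)/10$. Suppose that $\gamma\in\mathsf F$ is the identity on $V_1,\dots,V_{j-1}$. Choose disjoint copies $V',V''$ of $V_j$ in $O\setminus\gamma V_j$. Composing $\gamma$ with the $3$-cycles $(\gamma V_j,V',V'')$ and $(V',V_j,V'')$ makes it the identity on $V_1,\dots,V_j$. So every element of $\mathsf F/\Gamma$ has a representative supported in $O$. Using two disjoint sets $O$, we see that $\mathsf F/\Gamma$ is Abelian.

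By \cite[Theorem A and Corollary 5.20]{Li} and Morita invariance of groupoid homology, there is a connective spectrum $\mathbb K$ with homology $H_*(\G)$ such that $[\mathsf F,\mathsf F]$ has the homology of the universal cover of $\Omega_0^\infty\mathbb K$. Hence $H_2(\Gamma;\Z)=\pi_2\mathbb K$. The Atiyah--Hirzebruch spectral sequence builds this group from subquotients of $H_2(\G;\Z)$, $H_1(\G;\F_2)$ and $H_0(\G;\F_2)$.
\end{proof}

\begin{lemma}\label{wr}
If $G$ is finitely generated and $n$ is large, then $G$ embeds in the normal closure of $\Alt(n)$ in $G^n\rtimes\Alt(n)$.
\end{lemma}

\begin{proof}
The normal closure contains all tuples whose product is trivial in $G^{\rm ab}$. Let $G_1\le G$ be the preimage of a free Abelian subgroup of finite index in $G^{\rm ab}$. Let $g_1,\dots,g_r$ lift a basis, with coordinate functions $n_i$. Then $g\mapsto(g,g_1^{-n_1(g)},\dots,g_r^{-n_r(g)})$ embeds $G_1$ in the group of such tuples. Finally $G$ embeds in $G_1^d\rtimes\operatorname{Sym}(d)$, where $d=[G:G_1]$, and two extra letters make all permutations even.
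\end{proof}

In an abstract cover of $\Gamma$, the objects that represent clopen sets need not commute. We describe them with the partial Boolean algebras of Kochen and Specker \cite{KoS}.

\begin{definition}
A \emph{model} is a set of \emph{events} with $0$, $1$, complements $e^c$, a reflexive symmetric relation of \emph{commutation}, and meets $e\wedge f$ of commuting events. Every pairwise commuting family must generate a Boolean algebra of pairwise commuting events. The relation $f\le e$, defined by $f\wedge e=f$, must be transitive. A model also carries an action of $P$ by automorphisms and a relation ``$w=1$ on $e$'' such that:
\begin{itemize}
\item for fixed $e$, these elements $w$ form a subgroup that fixes every $f\le e$;
\item for fixed $w$, these events $e$ are closed under passing to smaller events and under joins of commuting events;
\item if $w=1$ on $e$, then $pwp^{-1}=1$ on $pe$.
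\end{itemize}
\end{definition}

The clopen sets of $X$ form a model. An \emph{observable} is a partition of $1$ indexed by a finite set of values. We will constantly use two consequences of the axioms. First, a function of pairwise commuting observables commutes with everything that commutes with all of them. Second, if a partition commutes with the observables under discussion, then equalities and commutation can be checked after taking meets with each part $\delta$. We then say that we work \emph{on $\delta$}.

\begin{definition}
Let $\tau\colon X\to\T$ be a continuous map to a finite set, whose translates separate points. Let $\mathcal U_\rho$ be the partition generated by the maps $\tau\circ w$ with $|w|\le\rho$. A model with a $\T$-valued observable $\tau$ \emph{satisfies the relations of radius $\rho$} if:
\begin{itemize}
\item the observables $\tau\circ w$, $|w|\le\rho$, commute and take only joint values that occur in $X$;
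\item if $|w|\le\rho$ and $w$ is the identity on $U\in\mathcal U_\rho$, then $w=1$ on the corresponding event.
\end{itemize}
The action is \emph{finitely determined} if, for some $\rho$, every such model receives a $P$-equivariant Boolean homomorphism $U\mapsto e_U$ from the clopen sets of $X$ that respects $\tau$, and $w=1$ on $e_U$ whenever $w$ is the identity on $U$.
\end{definition}

\section{Central covers}\label{C}

\begin{theorem}\label{cover}
If the action is finitely determined, then $\Gamma$ is the quotient of a finitely presented perfect group by a central subgroup.
\end{theorem}

\begin{proof}
For $w\in P$, write $w_i$ for its $i$-th copy in $P^n$ and put $\bar w=w_1\cdots w_n$. Let $\Theta$ be generated by $P^n\rtimes\Alt(n)$ and by one copy $e_U(\Alt(n))$ of $\Alt(n)$ for each $U\in\mathcal U_\rho$. For a union of atoms, let $e_U$ be the corresponding product. We impose the following finitely many relations, where $p$ runs over the generators of $P$:
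\begin{itemize}
\item the copies commute with each other, and $e_X(\sigma)=\sigma$;
\item $p_i$ commutes with $e_U(\sigma)$ if $\sigma(i)=i$;
\item $\bar p\,e_U(\sigma)\bar p^{-1}=e_{pU}(\sigma)$ if $U$ and $pU$ are unions of atoms;
\item $w_i$ commutes with $e_U(\sigma)$ if $|w|\le\rho$ and $w$ is the identity on the atom $U$.
\end{itemize}
The group $\Theta$ maps to $\mathsf F$, with $e_U(\sigma)$ permuting the sheets over $U$. By conjugates, commutators and products, the image contains the even permutations of the sheets over every clopen set. It therefore contains $\Gamma$; see Step 4. Since $\Gamma$ has trivial centralizer, the map factors through the quotient $\Delta$ of $\Theta$ by its centre.

\emph{Step 1: supports.} For a set $I$ of sheets, let $\Theta_I$ be generated by the $p_i$ with $i\in I$ and by the $e_U(\Alt(I))$. Let $\Delta_I$ be its image in $\Delta$. These subgroups commute for disjoint sets, and $\Alt(n)$ permutes them. The sets $I$ below have at most $40$ elements. We have
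\begin{equation}\label{cent}
\text{an element of $\Delta_I$ that commutes with $\Alt(n)$ is trivial.}
\end{equation}
Indeed, for a lift $x\in\Theta_I$, the map $\sigma\mapsto[x,\sigma]$ is a homomorphism to the centre, so it is trivial. Hence $x\in\Theta_{\sigma I}$ for all $\sigma$. Thus $x$ commutes with every $\Theta_J$ with $|J|=3$, and these generate $\Theta$.

\emph{Step 2: a model.} Call a homomorphism $e\colon\Alt(n)\to\Delta$ an \emph{event} if $e(\Alt(I))\subset\Delta_I$ for $|I|\ge5$, and $e^c(\sigma):=e(\sigma)^{-1}\sigma$ is a homomorphism whose image commutes with that of $e$. Let $\Delta_I^e$ be the centralizer in $\Delta_I$ of the image of $e^c$. Then
\begin{equation}\label{split}
[\Delta_I^e,\Delta_I^{e^c}]=1,\qquad \Delta_I^e\cap\Delta_I^{e^c}=1.
\end{equation}
The second equality follows from \eqref{cent}. For the first, take $x\in\Delta_I^e$, $y\in\Delta_I^{e^c}$, and $\sigma$ with $\sigma I\cap I=\emptyset$. Conjugation by $e(\sigma)$ sends $[x,y]$ to $[\sigma x\sigma^{-1},y]=1$.

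Say that $f$ \emph{commutes} with $e$ if $f(\Alt(I))\subset\Delta_I^e\times\Delta_I^{e^c}$ for $|I|\ge5$. For $|I|\le20$ the two components do not depend on $I$. The group $\Alt(n)$ has a presentation on the $3$-cycles $(1\,2\,i)$ in which each relation involves at most four letters. So the components extend to homomorphisms $f_e$ and $f_{e^c}$ on $\Alt(n)$.

The map $\sigma\mapsto\sigma$ has components $e$ and $e^c$, so $f^c$ splits too. By \eqref{split}, the four resulting homomorphisms have commuting images, and their product is $\sigma\mapsto\sigma$. Hence they are events, and commutation is symmetric. Put $e\wedge f=f_e$. Then
$$(e\wedge f)([\sigma,\sigma'])=[e(\sigma),f(\sigma')].$$
Since $\Alt(I)$ is perfect, an event that commutes with $e$ and $f$ commutes with $e\wedge f$. By repeated splitting, a finite pairwise commuting family consists of subproducts of one family of events with commuting images and product $\sigma\mapsto\sigma$. So it generates a Boolean algebra. The relation $f\le e$ means that the images of $f$ and $e^c$ commute, and it is transitive by \eqref{split}.

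Let $w\in P$ act by conjugation with $\bar w$. Declare $w=1$ on $e$ if all $w_i$ commute with the image of $e$. This passes to smaller events by \eqref{split}, and the other axioms are immediate. The model satisfies the relations of radius $\rho$. We therefore obtain events $e_U$ for all clopen sets $U$. By the formula for meets, $e_U(\sigma)$ acts on $X_n$ by permuting the sheets over $U$.

\emph{Step 3: $\Delta_I$ acts faithfully.} Fix distinct $a,b\notin I$. For $j\in I$ put
$$c(j,w,U)=w_j\,e_U((j\,a\,b))\,w_j^{-1}=(w_aw_b)^{-1}\,e_{wU}((j\,a\,b))\,w_aw_b .$$
By the first expression, conjugation by $p_j$ replaces $w$ by $pw$, and the other $p_l$ with $l\in I$ have no effect. By the second, conjugation by $e_V(\sigma)$ with $\sigma\in\Alt(I)$ replaces $j$ by $\sigma(j)$ if $wU\subset V$, and has no effect if $wU\cap V=\emptyset$.

Let $\gamma\in\Delta_I$ and $i\in I$. For all sufficiently small $U$, it follows that $\gamma$ conjugates $c(i,1,U)$ to $c(j,w,U)$, where $\gamma(x,i)=(wx,j)$ on $U$. If $\gamma$ acts trivially, then $j=i$ and $w=1$ on $e_U$. So $\gamma$ commutes with $e_U((i\,a\,b))$. Taking the product over a partition, $\gamma$ commutes with every such $(i\,a\,b)$. These generate $\Alt(n)$, so $\gamma=1$ by \eqref{cent}.

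\emph{Step 4: centrality.} Consider a $3$-cycle on legs $x\mapsto(w^{(l)}x,i_l)$ over $U$, for $l=1,2,3$. The three elements $c(i_l,w^{(l)},U)$ act as generators of the alternating group on five legs. So the $3$-cycle has a lift in some $\Delta_I$ with $|I|=5$. By Step 3 this lift does not depend on $I$. Step 3 also shows that a generator $p_i$ or $e_V((i\,j\,l))$ that maps the three legs to legs conjugates the lift to the lift of the conjugate $3$-cycle.

Let $\gamma\in\Delta$ act trivially. Following a word for $\gamma$ letter by letter, we see that $\gamma$ commutes with $e_U((i\,j\,l))$ for all small $U$. So the kernel of $\Delta\to\mathsf F$ centralizes $\Alt(n)$, and hence its normal closure.

Let $E$ be the normal closure of $\Alt(n)$ in $\Theta$. It is perfect and maps onto $\Gamma$. It contains the $e_U(\Alt(n))$, so $\Theta/E$ is a quotient of the finite group $P^{\rm ab}$. Hence $E$ is finitely presented. If $x\in E$ acts trivially, then $y\mapsto[x,y]$ is a homomorphism from $E$ to the centre of $\Theta$. Since $E$ is perfect, $x$ is central in $E$.
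\end{proof}

\begin{corollary}\label{fp}
If the action is finitely determined and satisfies the hypotheses of Lemma \ref{mult}, then $\Gamma$ is finitely presented.
\end{corollary}

\begin{proof}
The kernel of a perfect central extension of $\Gamma$ is a quotient of $H_2(\Gamma;\Z)$, so it is finitely generated.
\end{proof}

\section{A tiling with zippers}\label{X}

From now on $G=\langle g_1,\dots,g_d\mid r_1,\dots,r_q\rangle$ is residually finite and amenable, with $d\ge1$.

\subsection*{Grids}
For a large constant $\kappa$ put
$$L_k=2^{\lfloor\sqrt{\log_2(k+\kappa)}\rfloor},\qquad N_0=1,\qquad N_{k+1}=L_kN_k,\qquad\Omega=\varprojlim\Z/N_k .$$
Thus $L_k=k^{o(1)}$, while $L_k$ outgrows every power of $\log k$.

A point $\omega\in\Omega^2$ gives the vertex $v\in\Z^2$ the coordinates $\omega+v=\sum u_kN_k$, with \emph{digits} $u_k\in\{0,\dots,L_k-1\}^2$. A horizontal or vertical line has \emph{rank} at least $k$ if its constant coordinate is divisible by $N_k$. These lines form a grid of \emph{$k$-vertices}, \emph{$k$-edges} and \emph{$k$-faces}. The rank of a vertex is the smaller of the ranks of its two lines. The \emph{position} of a $k$-face is the digit $u_k$ of its lower left corner. The lines of rank $k$ cross a $(k+1)$-face in \emph{rows} and \emph{columns}, numbered $1,\dots,L_k-1$. We call $\omega$ \emph{generic} if no line has infinite rank.

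\subsection*{Drawings}
Take a path $p_1,\dots,p_{2d}$, the \emph{spine}, whose edges are named $1$ and $2$ alternately. Add edges $p_jq_j$ named $3$, and \emph{top edges} $q_{2i-1}q_{2i}$ named $1$. The loop through the $i$-th top edge represents $g_i$. Attaching the relators gives a complex $K$ with $\pi_1(K,p_1)=G$. Let $K_m$ be the cover given by the intersection of the kernels of all homomorphisms $G\to\operatorname{Sym}(m)$. These finite covers are computable. Each nontrivial loop of $K$ has no closed lift to $K_m$ once $m$ is large.

We draw the $1$-skeleton of $K_m$ in a $(k+1)$-face, with straight edges. Each lift of an edge $p_jq_j$ gets its own column, and the columns are ordered by $j$. Each lift of the spine and each lift of a top edge gets its own row, with the top edges above the spines. We use the columns numbered $L_k/4+4^i$ and the rows numbered $L_k/2+4^i$, for $i=1,2,\dots$. The drawing \emph{fits} if all the powers $4^i$ used are less than $L_k/4$.

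The drawn vertices are \emph{nodes}, the drawn edges are \emph{zippers}, and the midpoint of a zipper is its \emph{fold}. A fold is a $k$-vertex. The unit edges of a zipper named $i$ have the \emph{mark} $(i,-)$ to the left of or below the fold, and $(i,+)$ on the other half. All other marks are blank.

We draw $K_m$ in every $(k_m+1)$-face. The increasing sequence $k_m$ is chosen so that the drawings fit and
\begin{equation}\label{gap}
N_{k_{m-1}+2}\le\log k_m .
\end{equation}
Specifically, a machine computes the drawings in turn, and waits before announcing each one until a time $t_m$ for which $k_m=2^{t_m}$ satisfies these conditions. The drawing at level $k$, if there is one, is then found by running the machine for $\log_2k$ steps. Drawings at different levels are disjoint.

Let $\zeta_i$ reflect each zipper named $i$ in its fold and fix all other vertices. A sum of two powers of $4$ determines its summands. Hence the mirror image of a crossing of two zippers is not a crossing. So an orbit of $\langle\zeta_1,\zeta_2,\zeta_3\rangle$ is either the set of nodes of one drawing, or a path with at most three vertices.

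\subsection*{Symbols and labels}
Each vertex will carry its digit $u_0$ and a \emph{label} from a finite set $\Lambda$. Each unit edge will carry a \emph{symbol}, which consists of a mark, a \emph{track} and a \emph{colour}. A track is blank, or $\rightarrow$, or $\leftarrow\!\lambda$ with $\lambda\in\Lambda$. A colour consists of bits $a,b,b'$, three work bits, and two fields $\ell^h,\ell^v$ of $\beta$ bits, which hold either zero or the name of a label. The \emph{star} of a vertex consists of its digit $u_0$, its label and its four symbols.

A label names a condition on the four symbols. The label $\gamma_k(i,j)$, for $(i,j)\ne(0,0)$, is as follows.
\begin{itemize}
\item[(a)] Let $i,j\ne0$. The vertical colour $z$ and the horizontal colour $z'$ pass straight through, and satisfy a condition $\Phi_k(i,j)$. The four marks are those of the drawing at level $k$, or blank if there is none. At a node, the label also records the underlying vertex of $K$.
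\item[(b)] Let $j=0$. The horizontal colour and mark pass through, and the vertical marks are blank. The bit $b'$ of the lower edge equals the bit $a$ of the upper edge. The horizontal track passes through, unless $i=1$ and the field $\ell^h$ of the upper edge is a label $\lambda$. In that case the left track is $\leftarrow\!\lambda$ and the right track is $\rightarrow$. The label is flagged \emph{first} if $i=1$ and \emph{last} if $i=L_k-1$.
\item[(c)] Let $i=0$. Exchange the coordinates in (b), using $b$, $\ell^v$ and a separate pair of flags.
\end{itemize}
For $i\ne j$, the condition $\Phi_k(i,j)$ is empty or equates one bit of $z$ with one bit of $z'$. For $i=j$, it says that $z=z'$, that certain fields vanish, and that the work bits are the inputs and output of a specified Boolean gate. This allows $O(\beta^2)$ labels, so we can fix $\beta$ with $|\Lambda|<2^\beta$.

\begin{lemma}\label{prog}
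For large $\kappa$, the conditions can be chosen so that the system $\Phi_k(i,j)(z_i,z_j)$, $0<i,j<L_k$, has exactly one solution $z^u$ for each $u\in(\Z/L_{k+1})^2$, and no others. Moreover:
\begin{itemize}
\item the bits $a$, $b$ and $b'$ of $z^u$ spell $u$, $u+(1,0)$ and $u+(0,1)$, padded with zeros;
\item $\ell^h(z^u_1)$ is $\gamma_{k+1}(u)$ if the second coordinate of $u$ is nonzero, and is zero otherwise; the same holds for $\ell^v$ and the first coordinate;
\item $z_i^u=0$ for $i>L_k/4$, and $\Phi_k(i,j)$ is empty for distinct $i,j>L_k/4$.
\end{itemize}
\end{lemma}

\begin{proof}
This is the fixed-point construction of \cite{DRS}. Given a program $\pi$, take the standard tableau circuit that simulates $\lfloor L_k^{1/10}\rfloor$ steps of a universal machine running $\pi$ on $(k+1,u)$, with $u$ as its only free input. It has fewer than $L_k/8$ gates. Give each gate a variable $z_i$, and express each wire as an equality of two bits. Wire the inputs to the bits $a$, and the outputs to the bits $b,b'$ and to the two fields of $z_1$. Identity gates ensure that each pair of variables shares at most one wire. Set all unused bits to zero. The solutions now correspond bijectively to the inputs $u$.

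The tableau is regular, so a single condition $\Phi_k(i,j)$ can be computed in time polynomial in $\log(k+\kappa)$ and the length of $\pi$, without running $\pi$. The same holds for the marks. By Kleene's recursion theorem there is a program $\pi$ of length $O(\log\kappa)$ that does this with its own text. On input $(k,u)$ it prints $u+(1,0)$, $u+(0,1)$ and the two fields determined by $\gamma_k(u)$. Its running time is polynomial in $\log(k+\kappa)$, uniformly in $\kappa$. For large $\kappa$, all the simulations therefore finish in time.
\end{proof}

Each generic $\omega$ now determines a \emph{generic configuration}. A vertex of rank $k$ has label $\gamma_k(u_k)$. Row $i$ and column $i$ of a $(k+1)$-face in position $u$ have colour $z_i^u$. Lines of rank $0$ have blank tracks. On a line of rank $k\ge1$, a $k$-edge whose left or lower end has label $\lambda$ carries $\leftarrow\!\lambda$ on its first $(k-1)$-edge and $\rightarrow$ on the rest. These configurations obey the following local rules.
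\begin{itemize}
\item[(L1)] Neighbouring stars agree on their common edge and have consecutive digits $u_0$. The condition named by each label holds.
\item[(L2)] A vertex of rank $0$ has label $\gamma_0(u_0)$, and a line of rank $0$ has blank tracks.
\item[(L3)] If the tracks before and after a vertex on one of its lines are $\rightarrow$ and $\leftarrow\!\lambda$, then its label is $\lambda$. If $u_0=0$, this happens on at least one of the two lines.
\item[(L4)] Along a zipper named $i$, the map $\zeta_i$ preserves the name of the mark and exchanges the flags \emph{first} and \emph{last} for that direction.
\end{itemize}

\subsection*{The action}
The \emph{type} $\tau(v)$ of a vertex lists the stars of $\xi v$, for all words $\xi$ in the $\zeta_i$. The star of a node depends only on the underlying vertex of $K$. By the description of the orbits, the set $\T$ of types is therefore finite. The type of $\zeta_iv$ is a function of the type of $v$.

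Let $P$ be the free product of seven groups of order two. It acts on generic configurations by moving the origin. Three generators are the $\zeta_i$. The other four move the origin across the adjacent horizontal or vertical unit edge that starts at an even or odd coordinate. Let $X\subset\T^P$ be the closure of the set of points $(\tau(w\omega))_{w\in P}$ with $\omega$ generic.

The type records the parities of the coordinates. So a translation $x\mapsto x+v$ is given by one word on each of the four parity classes. The following \emph{elementary loops} act trivially on clopen sets, because they do so at generic points:
\begin{itemize}
\item[(E1)] the boundary of a unit square;
\item[(E2)] $\zeta_i$, away from the zippers named $i$ and at their folds;
\item[(E3)] the \emph{ladder} $\zeta_i(x+\mathbf e)=\zeta_i(x)-\mathbf e$, if the unit edge $[x,x+\mathbf e]$ is marked $(i,\pm)$;
\item[(E4)] the relators $r_j$, read as words in the $\zeta_i$, on the set $V$ of nodes over $p_1$.
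\end{itemize}

\begin{theorem}\label{min}
$X$ is a Cantor set on which $\Z^2$ acts minimally. The loops of $K$ define a faithful action of $G$ on the clopen set $V$. The $\zeta_i$ generate an amenable group of homeomorphisms of the set of all nodes.
\end{theorem}

\begin{proof}
A finite pattern of a generic point involves only lines of finite rank, so it is determined by finitely many digits. It therefore recurs with bounded gaps in every generic configuration, and hence in every point of $X$. So $X$ is minimal. It is infinite, since the zippers have unbounded lengths. The group $G$ acts on $V$ by (E4), and faithfully by the choice of the $K_m$. On the set of all nodes, the $\zeta_i$ act through the wreath product of $G$ with the symmetric group on the vertices of $K$.
\end{proof}

\section{Local relations}\label{R}

\begin{theorem}\label{det}
The action of $P$ on $X$ is finitely determined.
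\end{theorem}

Let $\T_\infty$ be the set of types that occur in generic configurations at vertices of arbitrarily large rank. Choose $k_*$ such that
\begin{itemize}
\item[(L5)] every $k_*$-vertex has its type in $\T_\infty$.
\end{itemize}
This is a local rule, since a bounded patch determines the first $k_*$ digits. Take $\rho$ so large that the relations of radius $\rho$ include (L1)--(L5), (E1)--(E4), and the expression of $\tau$ by finitely many stars.

Fix a model satisfying these relations. We write $\tau(x+v)$, $\tau(\zeta_ix)$ and so on for the translates of the observable $\tau$. These make sense because every translate of $\tau$ commutes with the parities. The formulas obtained below do not depend on the model. In particular they hold in $X$.

We use the following elementary fact.
\begin{itemize}
\item[$(*)$] Two vertices on lines of rank at least $k$, at distance less than $N_k/2$, lie on $k$-edges with a common end. If one of them is a $k$-vertex, it can be taken as this end.
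\end{itemize}

\begin{lemma}\label{dig}
There are commuting observables $u_0,u_1,\dots$ that commute with the star of every $x+v$ and behave under translations as the digits of a point of $\Omega^2$. On each value of $(u_0,\dots,u_k)$:
\begin{itemize}
\item[(i)] the labels of vertices of rank $\le k$, the marks and tracks on lines of rank $\le k$, and the colours on lines of rank $<k$ are those of a generic configuration;
\item[(ii)] the symbol is constant along each $k$-edge of a line of rank $>k$.
\end{itemize}
Moreover, the stars of all the vertices $x+v$ commute with each other.
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=0$ is given by (L1) and (L2). Work on a value of $(u_0,\dots,u_k)$, which fixes the $(k+1)$-faces.

The labels known by (i) make the colour of each row and column constant across a face. Every row meets every column, so their colours commute. Row $i$ and column $i$ have the same colour $z_i$. Hence the $z_i$ commute pairwise, and they solve $\Phi_k$. By Lemma \ref{prog} they form a tuple $z^u$, and this defines an observable $u$ for each face. By (b) and (c), $u$ increases by $(1,0)$ or $(0,1)$ when we pass to the next face. Let $u_{k+1}$ be this observable for the face containing $x$. It determines all colours on lines of rank $k$.

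Now consider a $(k+1)$-edge, say horizontal. Its colour and mark are constant, and so is its track to the right of column $1$ of the face above. These three observables meet every column of that face, so they commute with $u_{k+1}$. The track to the left of column $1$ is a function of $z_1$ and of the track to the right. Thus all symbols commute with $u_{k+1}$. By (L3), so do all labels.

Fix the value of $u_{k+1}$ as well. If the line has rank $>k+1$, then $\ell^h(z_1)=0$ and the track is constant along the edge. If it has rank $k+1$, then the track is the generic one. Rule (L3) then forces the labels of rank $k+1$, and they force the marks on lines of rank $k+1$. This completes the induction.

Finally, on a value of $(u_0,\dots,u_{k+1})$, consider a vertex that is not a $k$-vertex. Its star is constant, or is a function of the star at either end of the $k$-edge through it. For large $k$, fact $(*)$ shows that two given stars are functions of a single star. So they commute.
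\end{proof}

\begin{lemma}\label{mir}
Let $D_i$ be the event that $x$ lies on an edge marked $(i,\pm)$, and let $\delta$ be a value of $(u_0,\dots,u_k)$. On $D_i\wedge\delta$ the following holds.
\begin{itemize}
\item If the line of this edge has rank $\le k$, then $\zeta_i$ is the translation prescribed by the drawing.
\item Otherwise, modulo $N_{k+1}$, the map $\zeta_i$ negates the coordinate along the line and preserves the other coordinate.
\end{itemize}
Moreover, $\tau$ commutes with all digits.
\end{lemma}

\begin{proof}
In the first case the marks are known by Lemma \ref{dig}. Apply (E2) at the fold and then (E3) repeatedly.

In the second case, let the line be horizontal and use induction on $k$. The mark is constant along a $(k+1)$-edge. By (E3), it suffices to treat a $k$-vertex $x$ with $u_k=(1,0)$. By induction $y=\zeta_ix$ is a $k$-vertex. By (L4) it is flagged \emph{last}, so $u_k(y)$ is $(-1,0)$ or $(0,0)$. The vertex $x+(L_k-2)N_k\mathbf e_1$ is flagged \emph{last}, so $y-(L_k-2)N_k\mathbf e_1$ is flagged \emph{first}. Thus $u_k(y)$ is $(-1,0)$ or $(-2,0)$. Hence $u_k(y)=(-1,0)$, as required.

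It follows that $\zeta_i$ permutes the events $D_i\wedge\delta$. By (E2) it fixes the events $D_i^c\wedge\delta$. So if an observable commutes with $D_i$ and with the digits, then its $\zeta_i$-translate commutes with the digits. By induction on $\xi$, this applies to the stars of all the $\xi x$, which make up $\tau$.
\end{proof}

The \emph{edge type} of a unit edge consists of its symbol and, if it is marked, the symbol of its mirror edge. It is a function of $\tau$ at either end.

\begin{lemma}\label{loc}
Work on a value of $(u_0,\dots,u_{k+1})$.
\begin{itemize}
\item[(i)] Edge types on lines of rank $\le k$ are determined. So is $\tau$ at each vertex that lies on no line of rank $>k$.
\item[(ii)] On a line of rank $>k$, the edge type is constant along each $k$-edge, and it determines $\tau$ at the interior vertices of that $k$-edge.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), the $\zeta_i$ act by known translations inside a drawing, so Lemma \ref{dig} gives all the data.

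In (ii), Lemma \ref{mir} shows that the mirror of a marked $k$-edge is a $k$-edge of a line of rank $>k$, with known digits $u_0,\dots,u_k$. Both symbols are constant by Lemma \ref{dig}. At an interior vertex and at its mirror image, the label and the transverse symbols are determined by these digits. The transverse marks are blank, so no further vertices contribute to $\tau$.
\end{proof}

The next lemma concerns $X$ itself.

\begin{lemma}\label{loop}
Suppose that $w\in P$ fixes generic points arbitrarily close to $x\in X$. Then the path of $w$ at $x$ can be contracted using elementary loops. In particular $w$ is the identity near $x$, and $\G$ is Hausdorff.
\end{lemma}

\begin{proof}
Using ladders, replace each step $\zeta_i$ on a line of finite rank by a translation. Suppose that steps on lines of infinite rank remain. A plane has at most one such line in each direction. Let $v$ be their intersection if there are two, and any vertex on the line if there is one. The marks on these lines can change only at $v$. By Lemma \ref{mir} the same description holds at $\zeta_iv$. So ladders and squares turn the path into a translation to $v$, then a word $\xi$ in the $\zeta_i$, then a translation.

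Suppose that $\xi$ cannot be contracted by cancellation, (E2) and (E4). We claim that it displaces generic points $v'\to v$ by vectors tending to infinity.
\begin{itemize}
\item With one line of infinite rank, $\xi$ reduces to a single reflection, and its fold recedes to infinity.
\item With two such lines, $v'$ and $\xi v'$ are $j$-vertices with $j\to\infty$, so it suffices to see that they differ. If $v$ is not a node, $\xi$ is a nontrivial reduced path in a tree. If $v$ is a node, $\xi$ is a path in $K$ that is not a null-homotopic loop, so its lifts to $K_m$ are not closed for large $m$.
\end{itemize}
Translations act freely on generic points, so the claim contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
\emph{All translates of $\tau$ commute.} By Lemma \ref{loc} and $(*)$, two observables $\tau(x+v)$ and $\tau(x+v')$ are, on each value of enough digits, functions of the type of one vertex. So they generate a Boolean algebra $\mathcal B$, which contains the digits.

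We check that $\tau(\zeta_ix+v)$ belongs to $\mathcal B$. Off $D_i$ it equals $\tau(x+v)$. On $D_i$, take $N_k>2|v|$ and fix $u_0,\dots,u_{k+1}$. If the zipper has rank $\le k+1$, then $\zeta_i$ is a translation. Otherwise these digits are known at $\zeta_ix$. By Lemma \ref{loc}, $\tau(\zeta_ix+v)$ is then a function of $\tau(y)$, where $y$ is an end of a marked $k$-edge through $\zeta_ix$. This is a function of $\tau(\zeta_iy)$, and $\zeta_iy$ is a translate of $x$ by (E3). Thus $\mathcal B$ is $P$-invariant, and each $\tau\circ w$ is a fixed function of a finite patch of types in the plane.

\emph{Only points of $X$ occur.} An ultrafilter of $\mathcal B$ gives a configuration of types. It suffices to find each of its finite patches in a generic configuration. We use Lemma \ref{loc} in three cases.
\begin{itemize}
\item If no line has infinite rank, the configuration is generic.
\item If a vertex $v$ has infinite rank, then $\tau(v)\in\T_\infty$ by (L5). A generic vertex of the same type and of large rank has the same patch around it.
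\item If exactly one line has infinite rank, its edge type $\epsilon$ is constant. The patch is determined by $\epsilon$ and finitely many digits. By (L5), $\epsilon$ occurs next to generic vertices of arbitrarily large rank, and hence along arbitrarily long segments of lines of arbitrarily large rank. The required digits occur on such a segment.
\end{itemize}
This gives the equivariant homomorphism $U\mapsto e_U$.

\emph{All local identities hold.} Let $w$ be the identity on $U$, and let $x\in U$. By Lemma \ref{loop}, $w$ is a product of conjugates of elementary loops, each valid near $x$. So $w=1$ on $e_{U'}$ for a neighbourhood $U'$ of $x$. By compactness, $w=1$ on $e_U$.
\end{proof}

\section{Homology}\label{H}

\begin{theorem}\label{hom}
Comparison holds, $H_2(\G;\Z)$ is finitely generated, and $H_0(\G;\F_2)$ and $H_1(\G;\F_2)$ are finite.
\end{theorem}

\begin{proof}
\emph{Comparison.} Let $\mu$ be Haar measure on the generic points, spread equally over the sheets. It is invariant, since $P$ acts on generic points by translations on countably many pieces. By Lemma \ref{loc}, membership in a given clopen set is periodic outside a fixed neighbourhood of the lines of rank $>k$. So its frequency in $j$-faces converges uniformly to its measure as $j\to\infty$. If $\mu(U)<\mu(V)$, every large face has fewer points of $U$ than of $V$, and we match them in lexicographic order.

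\emph{A chain complex.} Let $E$ be the disjoint union, over $i$, of the sets of $x$ whose right or upper edge is marked $(i,-)$. On the germs with a given source, build a $2$-complex. Its edges are the unit steps and the steps $\zeta_i$ from points of $E$. Its $2$-cells are the squares, one ladder at each point of $E$, and the relators at each point of $V$. By Lemma \ref{loop} it is simply connected.

The cellular chains of these complexes are the stalks of a complex of projective modules $P_2\to P_1\to P_0\to C(X,\Z)\to0$ over $\Z\G=C_c(\G,\Z)$. This complex is therefore exact. Groupoid homology is $\operatorname{Tor}^{\Z\G}(C(X,\Z),C(X,\Z))$; see \cite[Section 2]{Li}. The complex of coinvariants is
$$C(X)\oplus C(E)\oplus C(V)^q\longrightarrow C(X)^2\oplus C(E)\longrightarrow C(X).$$
It computes $H_0$ and $H_1$. The group $H_2$ is its group of $2$-cycles modulo the images of the cycles of $P_2$. The terms $C(X)$ form the subcomplex that computes $H_*(\Z^2;C(X))$. The component $C(E)\to C(E)$ is $1-T$, where $T$ pushes a function one step towards the fold and discards what reaches the fold.

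\emph{Degree two.} A vertex of infinite rank is determined by its type, so $V$ contains at most one such point. Consider a $2$-cycle whose $q$ relator components vanish there. These components are supported on nodes of bounded rank, where the relators can be filled with ladders and squares. So they can be removed using cycles of $P_2$.

The ladder component $f$ then satisfies $f=Tf$. Starting from the endpoints, we find that $f$ vanishes on all finite zippers. These are dense in $E$, so $f=0$. What remains is a $\Z^2$-invariant function, which is constant. Hence $H_2(\G;\Z)$ has at most $q+1$ generators.

\emph{The plane modulo two.} Put $M=C(X,\F_2)$ and $\mathsf R=\F_2[\Z^2]$. We show that $H_*(\Z^2;M)$ is finite. The submodule $M_0=C(\Omega^2,\F_2)$ has finite homology, namely $\varinjlim H_*(N_k\Z^2;\F_2)$.

Let $1_\epsilon$ indicate that the edge to the right of the origin has edge type $\epsilon$. Let $M'$ be generated by $M_0$, by the products $g1_\epsilon$ with $g$ a locally constant function of the first coordinate of $\omega$, and by their vertical analogues. We may discard the $\epsilon$ that occur only on lines of bounded rank. We may also discard one more $\epsilon$ in each direction, because $\sum1_\epsilon=1$.

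The sum of $M_0$ and the translates of the remaining spaces, one for each $\epsilon$ and each line, is direct. Indeed, over a point of $\Omega^2$ with exactly one line of infinite rank, that line can take any edge type that occurs at unbounded rank, while all other edge types stay fixed. So $M'/M_0$ is a finite sum of modules induced from the $\Z$-module $C(\Omega,\F_2)$. By Shapiro's lemma, $M'$ has finite homology.

Let $\chi_{k,t}$ be the indicator of the $k$-vertices of type $t$. Each $f\in M$ depends on a square patch of types. For large $k$, Lemma \ref{loc} gives the following description.
\begin{itemize}
\item Where the patch contains a $k$-vertex, $f$ depends only on the location and type of that vertex. (Apply the lemma with $k-2$.)
\item Elsewhere, $f$ depends on $u_0,\dots,u_{k+1}$ and on the edge type of at most one line of rank $>k$.
\end{itemize}
Modulo $M_0$, we may add or remove the contribution of lines of any bounded rank. So $f\in M'+\sum_t\mathsf R\chi_{k,t}$ for all large $k$. Thus $M/M'$ is a directed union of submodules $N$ with $|\T|$ generators.

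Each $N$ has $\dim H_0(N)\le|\T|$. The space of invariants $H_2(N)$ embeds in $H_2(M/M')$, which is finite because $H_2(M)=\F_2$ and $H_1(M')$ is finite. Finally,
$$\dim H_0(N)-\dim H_1(N)+\dim H_2(N)=\operatorname{rank}_{\mathsf R}N\ge0 .$$
So $\dim H_1(N)$ is bounded too. Hence $M/M'$ has finite homology, and so does $M$.

\emph{The zippers modulo two.} It remains to show that the cokernel of $1-T$ on $C(E,\F_2)$ is finite. A function supported on zippers of bounded rank vanishes in it. So does each $g1_\epsilon$. Indeed, on lines of large rank its sum along a $j$-edge is zero for large $j$, because the period of $g$ repeats an even number of times.

By the description above, any finitely many classes are therefore represented by functions of the location and type of a nearby $k$-vertex, for a single $k$. Using $T$, we move their supports to that vertex or to the preceding one. So the cokernel has dimension at most $6|\T|$.
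\end{proof}

\begin{corollary}\label{isfp}
$\Gamma$ is finitely presented.
\end{corollary}

\begin{proof}
Combine Theorems \ref{det} and \ref{hom} with Corollary \ref{fp}.
\end{proof}

\section{Amenability}\label{A}

\begin{theorem}\label{am}
$\Gamma$ is amenable.
\end{theorem}

Let $S$ be a finite set of involutions, each of which is a generator of $P$ acting on one sheet, or a transposition of two sheets over a clopen set. Every finitely generated subgroup of $\Gamma$ lies in such a group $\langle S\rangle$. So it suffices to prove that $\langle S\rangle$ is amenable.

Let $k=k_m$ with $m\to\infty$, and put
$$J=k-3,\qquad R=N_{J-1},\qquad D=\lceil\log k\rceil .$$
We use the maximum norm on $\Z^2$, with balls $B_r$. A zipper is \emph{long} if its rank is at least $k$. By \eqref{gap}, all other zippers have length less than $D$.

\subsection*{Routes}
A \emph{route} is a sequence of unit steps and of reflections in long zippers. Its \emph{development} keeps track of a position in $\Z^2$, initially $0$, and of a diagonal sign matrix $A$, initially the identity. A unit step $\mathbf e$ adds $A\mathbf e$ to the position. A reflection keeps the position and changes the sign of $A$ in the direction of the zipper.

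For a box $B\ni0$, write $x\sim_Bx'$ if the two points lie on the same sheet, admit the same routes with all positions in $B$, and see the same types along them. An \emph{$r$-class} is a class of $\sim_{B_r}$.

Let $k/2\le j\le J$, let $v$ be a $j$-vertex, and let $x=v+o$. Consider a route from $x$ whose positions $d$ all satisfy $|o+d|<N_j$. Every long zipper that it meets passes through the current image of $v$. By induction on its length,
\begin{equation}\label{route}
\text{the route ends at }\ \xi v+A(o+d),
\end{equation}
where $\xi$ is the word formed by its reflections and $(A,d)$ is its final development. By Lemmas \ref{mir} and \ref{loc}, the available routes and the types along them depend only on $o$, on $\tau(v)$, and on the digits $u_0,\dots,u_{j+1}$ of $v$.

\subsection*{A finite substitute for $X_n$}
For each sheet and each value of $(\tau,u_0,\dots,u_{J+1})$ that occurs at a $J$-vertex, take a copy of the box $\{|o|<N_J\}$. Let $Y$ be their disjoint union. The preceding paragraph equips $Y$ with types, digits and reflections. Unit steps that leave a box are not available.

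The relations $\sim_B$ make sense on $Y$, and between $Y$ and $X_n$. For $B\subset B_{4R}$, each class $W\subset X_n$ is clopen and corresponds to a nonempty class $W'\subset Y$.

If $r\le N_j/4$, at most $9|\T|$ of the $r$-classes on a sheet of $Y$ contain points with given digits $u_0,\dots,u_{j+1}$. The factor $9$ accounts for the boundary of the box, which is visible only along the two lines through the nearest $j$-vertex. Conversely, an $N_{j-1}$-class determines $u_0,\dots,u_{j-2}$, which can be read from the colours. Since $L_k=k^{o(1)}$, we obtain the following bounds in $Y$, uniformly for $k/2\le j\le i\le J-2$:
\begin{itemize}
\item[(C1)] there are at most $k^{o(1)}N_j^2$ classes of radius $3N_j$;
\item[(C2)] an $(N_j/2)$-class contains at most $k^{o(1)}(N_i/N_j)^2$ classes of radius $3N_i$, and at most $k^{o(1)}(R/N_j)^2$ points.
\end{itemize}

Each $s\in S$ moves $x\in X_n$ by a change of sheet, a straight translation of length at most $D$, or a long reflection. For large $k$, the $D$-class of $x$ determines the move. Let $s$ make the same move on $Y$ if both ends are at distance more than $2D$ from the boundary, and let it fix the point otherwise. This defines an involution of $Y$.

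Write $(A,c)=(A_s(y),c_s(y))$ for the development of the move. It depends only on the $4D$-class of $y$. By concatenation of routes, both in $X_n$ and in $Y$,
\begin{equation}\label{equi}
s\text{ maps the $\sim_B$-class of $y$ onto the $\sim_{A(B-c)}$-class of $sy$,}
\end{equation}
provided that both boxes contain $B_{4D}$. For $F\colon Y\to\mathbb R^2$, define $F^s$ by
$$F^s(sy)=A_s(y)\bigl(F(y)-c_s(y)\bigr).$$

\begin{lemma}\label{gauss}
There is a random function $F\colon Y\to\mathbb R^2$ such that $\max|F|\le R/4$ with probability tending to $1$ and, for each $s\in S$, the total variation distance between the laws of $F$ and $F^s$ tends to $0$.
\end{lemma}

\begin{proof}
Let $E_r$ be the matrix whose entry $(y,y')$ is $1$ if $y\sim_{B_r}y'$ and $0$ otherwise. It is positive semidefinite. For $k/2\le j\le J-2$, let $Q_j$ be the average of $E_r$ over $N_j<r\le2N_j$. Put
$$\theta=k^{-3/4},\qquad\alpha_j=k^{-3}(1+\theta)^{J-2-j},\qquad\Sigma=k^{-3}R^2I+\sum_j\theta\alpha_jN_j^2Q_j .$$
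Let the two coordinates of $F$ be independent centred Gaussian vectors with covariance $\Sigma$. Each variance is at most $2k^{-3}R^2$, and $|Y|\le e^{k^2}$. A union bound proves the first assertion.

By Cauchy--Schwarz and (C2), the quadratic form $N_j^2E_{3N_j}$ is at most $k^{o(1)}N_i^2Q_i$ for $i>j$, and at most $k^{o(1)}R^2I$. Since $\alpha_j=k^{-3}+\sum_{i>j}\theta\alpha_i$, we get
\begin{equation}\label{low}
\Sigma\ \ge\ k^{-o(1)}\alpha_jN_j^2E_{3N_j}.
\end{equation}

\emph{The mean.} A coordinate of $F^s$ has a mean $b$ that is constant on $4D$-classes and bounded by $D$. Apply \eqref{low} and (C1) with the smallest $j$. Then $\alpha_j\ge k^{-3}\exp(k^{1/4}/4)$, so
$$b^{\top}\Sigma^{-1}b\le k^{o(1)}/\alpha_j\longrightarrow0 .$$

\emph{The covariance.} The signs $A_s$ agree at any two points where $\Sigma$ has a nonzero entry. So a coordinate of $F^s$ has covariance $\Sigma+\sum_jZ_j$, where
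$$Z_j(y,y')=\theta\alpha_jN_j^2\bigl(Q_j(sy,sy')-Q_j(y,y')\bigr).$$
By \eqref{equi}, $s$ changes the largest radius of equivalence of two points by at most $D$, once that radius exceeds $5D$. Hence the entries of $Z_j$ have three properties:
\begin{itemize}
\item their absolute value is at most $D\theta\alpha_jN_j$;
\item they depend only on the $3N_j$-classes of $y$ and $y'$;
\item they vanish unless $y$ and $y'$ lie in the same $(N_j/2)$-class.
\end{itemize}
As a matrix indexed by $3N_j$-classes, $Z_j$ therefore has at most $k^{o(1)}$ nonzero entries in each row, by (C2). So $\pm Z_j\le k^{o(1)}\theta\alpha_jN_jE_{3N_j}$.

Put $M_j=\Sigma^{-1/2}Z_j\Sigma^{-1/2}$. By \eqref{low} its operator norm is at most $k^{o(1)}\theta/N_j$. By (C1) its rank is at most $k^{o(1)}N_j^2$. Therefore $|\operatorname{tr}M_iM_j|\le k^{o(1)}\theta^2N_i/N_j$ for $i\le j$. Summing the geometric series gives
$$\Bigl\|\sum_jM_j\Bigr\|_{\rm HS}^2\le k^{1+o(1)}\theta^2\longrightarrow0 .$$
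With $M=\sum_jM_j$, the relative entropy of the two laws in one coordinate is
$$\tfrac12\bigl(b^\top\Sigma^{-1}b+\operatorname{tr}M-\log\det(I+M)\bigr).$$
This tends to $0$, and Pinsker's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{am}]
\emph{An almost invariant family of clopen sets.} Consider the pairs $(W,h)$, where $h\in B_R$ and $W\subset X_n$ is a class for the box $h+B_{3R}$. Let $\cS(F)$ be the set of pairs for which the average of $F$ over $W'$ lies within $R/2$ of $h$.

Call $F$ \emph{good} if $\max|F|\le R/4$. Then $\cS(F)$ contains every pair $(W,0)$, and all its pairs have $|h|\le3R/4$. For such pairs put
$$s(W,h)=(sW,A(h-c)),$$
where $(A,c)$ is the development of $s$ on $W$. By \eqref{equi} this is again a pair. If $F$ and $F^s$ are both good, then $\cS(F^s)=s\cS(F)$.

Form a finite graph whose vertices are the sets $\cS(F)$ with $F$ good. Join $\cS$ to $s\cS$ by an edge labelled $s$ whenever both are vertices. Let $\nu$ be the law of $\cS(F)$, conditioned on $F$ being good. By Lemma \ref{gauss}, the mass of the vertices without an $s$-edge tends to $0$. So does the sum of $|\nu(s\cS)-\nu(\cS)|$ over the $s$-edges.

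\emph{Closed paths give amenable groups.} Fix a vertex $\cS$, and let $H\le\langle S\rangle$ be the group of labels of closed paths at $\cS$. Such a path permutes the pairs in $\cS$ and attaches a sign matrix to each. The paths that fix every pair and give trivial signs define a subgroup $H_0$ of finite index in $H$.

Let $\gamma\in H_0$ and $(W,0)\in\cS$. On $W$, the element $\gamma$ is given by a single route. After an initial part of the path with development $(A,d)$, the vector $0$ has become $-Ad$. So the route stays in $B_R$, and its final development is trivial. Write $x\in W$ as $v+o$, with $v$ a $J$-vertex and $o\in[-N_J/2,N_J/2)^2$. By \eqref{route},
$$\gamma x=\xi v+o,$$
where the word $\xi$ depends only on the path and on $W$.

Divide each $W$ according to the value of $o$ and to whether $v$ is a node. This gives finitely many $H_0$-invariant sets that cover $X_n$.
\begin{itemize}
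\item If $v$ is not a node, the orbits have at most three points. So $H_0$ acts through a metabelian group.
\item If $v$ is a node, $H_0$ acts through a subquotient of the amenable group of Theorem \ref{min}.
\end{itemize}
Thus $H_0$ embeds in a finite product of amenable groups, and $H$ is amenable.

\emph{Lifting the measure.} In each component of the graph choose a root, with its group $H$. For each vertex $\cS$ let $\gamma_\cS$ be the label of a path from the root to $\cS$. The finitely many elements $\gamma_{s\cS}^{-1}s\gamma_\cS$, one for each edge, lie in $H$. Choose a probability measure $\eta$ on $H$ that they move by at most $1/k$ in $\ell^1$. Using the appropriate $\eta$ in each component, form
$$\sum_\cS\nu(\cS)\,\gamma_\cS\eta .$$
These probability measures on $\langle S\rangle$ are asymptotically invariant under $S$. By Reiter's criterion, $\langle S\rangle$ is amenable.
\end{proof}

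\section{Embeddings}\label{E}

\begin{proof}[Proof of Theorem A]
Construct $X$ from $G$, and take $n\ge100$ as in Lemma \ref{wr}. The simple group $\Gamma$ is finitely presented by Corollary \ref{isfp} and amenable by Theorem \ref{am}. Extend the action of $G$ on $V$ by the identity, and let one copy of $G$ act on each sheet. This embeds $G^n\rtimes\Alt(n)$ in $\mathsf F$. The normal subgroup $\Gamma$ contains $\Alt(n)$, so it contains a copy of $G$ by Lemma \ref{wr}.
\end{proof}

\begin{corollary}
Every finitely generated amenable linear group, and every finitely generated metabelian group, embeds in a finitely presented simple amenable group.
\end{corollary}

\begin{proof}
A finitely generated amenable linear group $G$ has a solvable normal subgroup $G_1$ of finite index \cite{Ti}. By \cite{Th}, every finitely generated solvable linear group embeds in a finitely presented solvable linear group. Let $G_2$ be such a group containing $G_1$. It is residually finite by Malcev's theorem. Then $G$ embeds in $G_2\wr(G/G_1)$, to which Theorem A applies.

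A finitely generated metabelian group embeds in a finitely presented metabelian group \cite{Ba}, and the latter is residually finite \cite{Ha}.
\end{proof}

\begin{corollary}
There is no common recursive upper bound for the time complexity of the Word Problem, or for the Dehn functions, of finitely presented simple amenable groups. In particular, these groups form infinitely many quasi-isometry classes.
\end{corollary}

\begin{proof}
For every recursive set, there is a finitely presented residually finite solvable group whose Word Problem is at least as hard as membership in that set \cite{KMS}. Apply Theorem A to these groups. The Word Problem of a finitely generated subgroup reduces in linear time to that of the ambient group, which gives the first assertion.

A recursive bound for the Dehn functions would give a recursive bound for the Word Problem. Finally, the Dehn function of a finitely presented simple group is recursive, and its growth type is a quasi-isometry invariant. So finitely many quasi-isometry classes would give such a bound.
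\end{proof}

\end{document}
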